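\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Fields of definition in higher rank]{Explicit bounds on the field of definition of affine invariant submanifolds of higher rank}
\author{Claude}
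\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM$ be an affine invariant submanifold of rank at least two in genus $g$. We prove that its field of definition is generated by algebraic integers all of whose conjugates have absolute value at most $9(g-1)^2$. In each degree, the discriminant of this field is therefore bounded by an explicit polynomial in $g$.

The same method shows that there are at most $g^{Cg^3}$ such submanifolds, with $C$ an absolute constant. This makes the higher rank finiteness theorem of Eskin, Filip and Wright quantitative.

The proofs combine cylinder deformations with a maximum principle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
By work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, the $GL^+(2,\bR)$--orbit closure of a translation surface is an affine invariant submanifold $\cM$, locally cut out by real linear equations in period coordinates. The smallest field that can serve for the coefficients is the \emph{field of definition} $\bk(\cM)$. The \emph{rank} of $\cM$ is half the dimension of the image of its tangent space in absolute cohomology.

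Wright proved that $\bk(\cM)$ is a number field, and that its degree times the rank is at most the genus \cite[Theorems 1.1 and 1.5]{W1}. A bound on the degree leaves infinitely many candidate fields. In rank one this is unavoidable, because every real quadratic field occurs in genus two \cite{Ca,Mc}. In higher rank only finitely many fields occur in each genus \cite{EFW}, but the proof gives no indication of which ones. Wright has asked for an effective proof of finiteness in higher rank \cite[Problem 17.5]{W3}, and Filip has asked for effective bounds on arithmetic invariants such as discriminants \cite[Question 5.1.5]{F3}.

\subsection{Statement of results.}
A \emph{weak Perron number} is a positive real algebraic integer $\Lambda$ all of whose conjugates have absolute value at most $\Lambda$. For a stratum of genus $g$ surfaces with $n$ zeros, put
\[H=(g+n-1)^2\le 9(g-1)^2 .\]

\begin{thm}\label{T:main}
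If $\cM$ has rank at least two, then $\bk(\cM)$ is generated by weak Perron numbers that are at most $H$. In particular, if $d$ is the degree of $\bk(\cM)$, then
\[|\disc \bk(\cM)|\le d^{\,d}H^{d(d-1)} .\]
\end{thm}

Together with the bound $d\le g/2$, this places $\bk(\cM)$ on an explicit finite list depending only on $g$. For example, a quadratic field of definition has discriminant at most $324(g-1)^4$. The genus two examples show that the hypothesis on the rank cannot be dropped.

\head{Counting.} Wright deduced from his theorem that there are only countably many affine invariant submanifolds. In higher rank we control the linear equations themselves, which gives the following.

\begin{thm}\label{T:count}
There is a computable absolute constant $C$ such that the number of affine invariant submanifolds of rank at least two in genus $g$ is at most $g^{Cg^3}$.
\end{thm}

\head{Individual surfaces.} Theorem \ref{T:main} also gives a criterion that can be checked on a single surface.

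\begin{cor}\label{C:hol}
Suppose that the holonomy field of $(X,\omega)$ contains no irrational weak Perron number that is at most $H$.
\begin{enumerate}
\item Every affine invariant submanifold containing $(X,\omega)$ has rank one or is defined over $\bQ$.
\item If $(X,\omega)$ generates an algebraically primitive Teichm\"uller curve in the minimal stratum, then the only affine invariant submanifolds containing it are its orbit and its component of the stratum.
\end{enumerate}
\end{cor}

In prime genus, the conclusion of (2) was known without any hypothesis on the field \cite[Section 8]{W1}.

\subsection{Previous results.}
Filip showed that $\bk(\cM)$ is totally real and that $\cM$ is an algebraic variety \cite{F1,F2}. Eskin, Filip and Wright then proved the following.

\begin{thm}[\cite{EFW}, Theorem 1.5]
In each stratum, all but finitely many affine invariant submanifolds have rank one and a field of definition of degree at most two.
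\end{thm}

Their proof is not effective, and we do not use this theorem. Baldi and Urbanik \cite{BU} gave another proof, together with an algorithm that computes the maximal atypical orbit closures of a given stratum. They note that in many cases their method also yields a priori bounds on the degrees of defining polynomials. To our knowledge, no bound given by a formula in $g$ was previously available for the discriminant of $\bk(\cM)$, or for the number of submanifolds of higher rank.

Complete classifications exist in special situations. They include higher rank in hyperelliptic components \cite{A1}, rank at least $g/2+1$ \cite{AW}, and rank $g/2$ with quadratic field of definition \cite{AA}. Rank two examples defined over $\bQ(\sqrt2)$ and $\bQ(\sqrt5)$ were found in \cite{EMMW}.

Our bounds are presumably far from sharp. We do not lower the bound $d\le g/2$, and we do not decide whether rank at least three forces $\bk(\cM)=\bQ$.

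\subsection{Tools and motivation.}
We degenerate $\cM$ to a three dimensional family with one direction of purely relative deformations. In that direction each marked point moves at its own speed, which we call its \emph{level}. The horizontal cylinders fall into two classes, and within each class the heights are proportional to differences of levels.

If one class is collapsed and the deformation is continued, the heights of the other class acquire a second expression in terms of levels. Comparing the two expressions gives equations with small integer coefficients. For instance, if two heights are proportional both to $(x,1)$ and to $(1-x,x)$, then $x^2=1-x$.

This way of producing equations is Apisa's technique of overcollapsing, see \cite{A1,AW}. The proportionality of heights is a form of his cylinder rigidity \cite{A2}, and three dimensional degenerations of this kind are central to the work of Apisa and Aulicino \cite{AA}. Relative deformations of periodic surfaces are studied in \cite{HW}.

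The new point is the Rigidity Theorem, which says that these equations always suffice, whatever the combinatorics. The difficulty is that a collapse records only the singularities that penetrate farthest into a neighboring cylinder. We recover the others by comparing the two sides of the collapse and applying Jensen's inequality.

\head{Organization.} Section \ref{S:prelim} lists the results we quote. Section \ref{S:walls} constructs the degenerations and derives the equations, and Section \ref{S:rigid} proves the Rigidity Theorem. Theorem \ref{T:main} and Corollary \ref{C:hol} are deduced in Section \ref{S:field}, and Theorem \ref{T:count} in Section \ref{S:count}.

\section{Cylinders and degenerations}\label{S:prelim}

Fix $\cM$ of rank at least two and write $\bk=\bk(\cM)$. We usually write $X$ for $(X,\omega)$, and $\Sigma$ for its set of zeros. We regard $\cM$ as an immersed manifold, so each point has a real tangent space $T\subset H^1(X,\Sigma;\bR)$. These spaces are identified along paths by parallel transport. Let $p$ be the projection to $H^1(X;\bR)$, and let $\langle\cdot,\cdot\rangle$ be the intersection form pulled back by $p$.

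Suppose $X$ is horizontally periodic. An \emph{edge} of $X$ is a horizontal saddle connection, oriented to the right. The set $E(X)$ of edges has $e=2g-2+n\le 4g-4$ elements, and there are at most $g+n-1$ horizontal cylinders. All cylinders below are horizontal. The \emph{diagram} of $X$ records the cyclic sequence of edges on the top and bottom of each cylinder.

A \emph{cross curve} of a cylinder $C$ is a saddle connection crossing $C$ once from bottom to top. The group $H_1(X,\Sigma)$ is generated by the edges and one cross curve per cylinder. The relations say that the top of each cylinder equals its bottom.

Let $\gamma_C$ be the core curve of $C$ and $h_C$ its height. Let $\gamma_C^*$ be the class that is $1$ on the cross curves of $C$, and $0$ on all edges and all other cross curves. Then $\langle\eta,\gamma_C^*\rangle=\eta(\gamma_C)$. For a set $\A$ of cylinders put $\sigma_\A=\sum_{C\in\A}h_C\gamma_C^*$. The \emph{twist space} $\Tw(X)$ consists of the classes in $T$ that vanish on all edges. It contains $\Im\omega$.

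Two cylinders are \emph{$\cM$--parallel} if their core curves define proportional functionals on $T$. An equivalence class for this relation will be called a \emph{class of cylinders}. We use the following results.

\begin{enumerate}
\item[(F1)] If $\eta\in T$ has coordinates in a field $F\subset\bR$ and $p(\eta)\ne0$, then $\bk\subset F$. Indeed, the monodromy orbit of $\eta$ spans $T$ by \cite[Theorem 5.1]{W1}. The field $\bk$ is totally real \cite{F1}.
\item[(F2)] The intersection form is nondegenerate on $p(T)$. This holds for every affine invariant submanifold \cite{AEM}.
\item[(F3)] If $\A$ is a class of cylinders, then $\sigma_\A\in T$ \cite[Theorem 5.1]{W2}.
\item[(F4)] The ratios of circumferences of $\cM$--parallel cylinders on surfaces in $\cM$ form a finite set \cite[Theorem 1.4]{MW}.
\item[(F5)] $\cM$ contains a horizontally periodic surface \cite{SW}.
\end{enumerate}

\subsection{Flattening.} Let $\A$ be a proper subset of the cylinders, and suppose that its closure contains no vertical saddle connection. Then every vertical trajectory leaves $\A$. The vertical separatrices that start into $\A$, followed until they leave it, cut $\A$ into finitely many rectangles. Each rectangle has exactly one singular point on each vertical side.

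As the heights in $\A$ tend to zero, the surface converges in the same stratum. In the limit each rectangle has become an edge. We call this \emph{flattening} $\A$.

\subsection{Shrinking edges.} Call $\xi\in T$ \emph{admissible} if it is nonnegative on edges and positive on core curves. Let $Z$ be the set of edges on which $\xi$ vanishes.

Define a translation surface $X[\xi]$ as follows. Delete $Z$ from the diagram, keep the heights, and use $\xi$ for the real parts of the periods. Mark the endpoints of all remaining edges. The surface $X[\xi]$ may be disconnected. It is the limit as $\e\to0^+$ of
\[X_\e=X[\xi+\e\Re\omega]\in\cM\]
in the partial compactification of \cite{MW}. By the presentation of $H_1(X,\Sigma)$ above, the relative cohomology of $X[\xi]$ is the annihilator of $Z$. Put
\[T_Z=\{\eta\in T:\eta(s)=0\text{ for all }s\in Z\}.\]

A class $\rho\in T_Z$ is \emph{exact on $X[\xi]$} if it vanishes on the closed curves of $X[\xi]$. In that case there is a function $r$ on the marked points of $X[\xi]$ such that $\rho$ takes the value $r(z')-r(z)$ on every path from $z$ to $z'$. We call $r(z)$ the \emph{level} of $z$.

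\begin{lem}\label{L:exact}
If $\dim T_Z=3$, then the classes in $T_Z$ that are exact on $X[\xi]$ form a line, defined over $\bk$.
\end{lem}

\begin{proof}
By the boundary formula of Chen and Wright \cite[Theorem 1.2]{CW}, $X[\xi]$ lies in an invariant subvariety $\cN$ of a product of strata, with a branch tangent to $T_Z\otimes\bC$. (If necessary, first perturb the $X_\e$ off the self-crossing locus of $\cM$.) Since $\dim\cN=3$, it is not a product of two invariant subvarieties.

For such $\cN$, \cite[Theorem 1.3]{CW} says that the absolute periods of any one component locally determine those of the others. It also says that the projection of $\cN$ to a factor is dense in an invariant subvariety. That subvariety has dimension at most three, so it has rank one by (F2). Hence the image of $T_Z$ in the absolute cohomology of $X[\xi]$ has dimension two. The kernel is cut out of $T$ by rational equations.
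\end{proof}

\section{Walls and strips}\label{S:walls}

A \emph{configuration} is a triple $(X,\xi,\rho)$, where $X\in\cM$ is horizontally periodic and $\xi$ is admissible, such that
\begin{enumerate}
\item $T_Z=\Span(\xi,\Im\omega,\rho)$,
\item $\rho$ is exact on $X[\xi]$, and
\item $p(\rho)\neq0$ in $H^1(X;\bR)$.
\end{enumerate}
The class $\Im\omega$ is not exact on $X[\xi]$, so it is independent of $\rho$. Both vanish on core curves, while $\xi$ does not. Therefore $\Tw(X)\subset\Span(\Im\omega,\rho)$. We call the configuration a \emph{wall} if $\dim\Tw(X)=1$ and a \emph{strip} if $\dim\Tw(X)=2$.

\subsection{Walls are plentiful.} Call a horizontally periodic $Y\in\cM$ \emph{reduced} if $\Tw(Y)=\bR\Im\omega$. By (F3), all cylinders of a reduced surface are $\cM$--parallel.

\begin{lem}\label{L:reduced}
$\cM$ contains a reduced surface.
\end{lem}

\begin{proof}
By (F5) we may choose a horizontally periodic $Y\in\cM$ with as few cylinders as possible. Shear it so that it has no vertical saddle connection. If $\dim\Tw(Y)\geq2$, move $\Im\omega$ in $\Tw(Y)$ until some heights, but not all, reach zero. This flattens some cylinders and gives a surface in $\cM$ with fewer cylinders, a contradiction.
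\end{proof}

Let $Y$ be reduced, and let $\gamma$ be one of its core curves. Define
\[P(Y)=\{\xi\in T:\ \xi(\gamma)=1,\ \xi(s)\ge0\text{ for all }s\in E(Y)\}/\bR\Im\omega .\]
A point of $P(Y)$ is determined by its values on edges. These values are bounded, because all circumferences are fixed. So $P(Y)$ is a compact convex polytope, and a multiple of $\Re\omega$ is an interior point.

The direction space of $P(Y)$ is $D=(\Im\omega)^\perp/\bR\Im\omega$, where the orthogonal is taken in $T$. The intersection form descends to $D$. It is nonzero there, because $\cM$ has rank at least two. Call a one dimensional face of $P(Y)$ \emph{good} if its direction is not in the radical of this form. The one dimensional faces at a vertex span $D$, so every vertex lies on a good face.

\begin{lem}\label{L:good}
Let $\xi$ be in the relative interior of a good face. Then there is a wall $(Y,\xi,\rho)$ such that $\rho$ has coordinates in $\bk$ and its image in $D$ spans the direction of the face.
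\end{lem}

\begin{proof}
We have $T_Z=\Span(\xi,\Im\omega,\eta)$, where $\eta$ represents the direction of the face. Let $\rho$ span the line in Lemma \ref{L:exact}. It vanishes on $\gamma$ and is not a multiple of $\Im\omega$. So it is a nonzero multiple of $\eta$ modulo $\Im\omega$. Since the face is good, $p(\rho)\ne0$.
\end{proof}

Each edge has positive length at some vertex of $P(Y)$. This gives the following.

\begin{cor}\label{C:keep}
If two cylinders of a reduced surface $Y$ share an edge, then there is a wall $(Y,\xi,\rho)$, with levels in $\bk$, such that they lie in the same component of $Y[\xi]$.
\end{cor}

\subsection{The structure of a strip.} Let $(X,\xi,\rho)$ be a strip. Then $\rho$ vanishes on edges, so on $X[\xi]$ the level is constant along each boundary component of a cylinder $C$. Let $\Delta(C)$ be the level of the top minus the level of the bottom. The interval between these two levels is the \emph{level interval} of $C$, and its length $w(C)=|\Delta(C)|$ is the \emph{weight} of $C$. Write $c(C)=\xi(\gamma_C)$ for the circumference.

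\begin{lem}\label{L:strip}
A strip has exactly two classes of cylinders, and each component of $X[\xi]$ meets both. The function $\Delta$ is positive on one class and negative on the other. Within each class the weights are proportional to the heights.
\end{lem}

\begin{proof}
There are at most two classes, by (F3). We have $\rho=\sum\Delta(C)\gamma_C^*$. Every edge lies on one top and one bottom, so
\begin{equation}\label{E:balance}
\sum c(C)\Delta(C)=0,
\end{equation}
where the sum is over any one component of $X[\xi]$.

If there were only one class, \eqref{E:balance} would give $\langle\eta,\rho\rangle=\sum\eta(\gamma_C)\Delta(C)=0$ for all $\eta\in T$. This contradicts (F2), since $p(\rho)\ne0$. So there are two classes $\A$ and $\B$, and $\rho=x\sigma_\A+y\sigma_\B$ for some $x,y$. Equation \eqref{E:balance} shows that $xy<0$ and that each component meets both classes.
\end{proof}

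In particular, levels change strictly monotonically along a vertical segment of $X[\xi]$ that stays in one class. Such a segment crosses each cylinder at most once.

We may \emph{twist} a class $\A$, by adding a multiple of $\sigma_\A$ to $\xi$. We may also \emph{stretch} it, by scaling its heights. These operations do not change the diagram, the levels or the circumferences, and we regard the result as the same strip. For all but countably many twists, the closure of $\A$ in $X[\xi]$ contains no vertical saddle connection.

\begin{lem}\label{L:collapse}
Let $(X,\xi,\rho)$ be a strip with classes $\A$ and $\B$. Suppose that the closure of $\A$ in $X[\xi]$ contains no vertical saddle connection. Then there is a wall $(Y,\xi,\rho)$, with the same set $Z$, such that $Y[\xi]$ is obtained from $X[\xi]$ by flattening $\A$.
\end{lem}

\begin{proof}
On $X[\xi]$, each vertical separatrix starting into $\A$ crosses finitely many edges, at interior points, and then enters $\B$. For small $\e$ the corresponding separatrices of $X_\e$ cross the same edges. In particular they cross no edge of $Z$.

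So $\A$ can be flattened on $X_\e$. This gives $Y\in\cM$, with a diagram independent of $\e$. Letting $\e\to0$ shows that $\xi$ is admissible on $Y$.

Edges of $Z$ are not subdivided, so they remain edges of $Y$. Conversely, suppose that one of the rectangles has width tending to zero with $\e$. The singular points on its two sides are at the same height, since otherwise $X[\xi]$ would have a vertical saddle connection in the closure of $\A$. So they are joined by an edge of $Z$.

Thus $Z$ and $T_Z$ are unchanged, and $(Y,\xi,\rho)$ is a configuration. It has only one class of cylinders, so it is a wall by Lemma \ref{L:strip}.
\end{proof}

We say that such a wall \emph{bounds} the strip and \emph{collapses} $\A$. Different twists can give different walls.

\subsection{Crossing a wall.} Let $(Y,\xi,\rho)$ be a wall, with cylinders $\B=\{B_j\}$ of heights $h_j$. On $Y[\xi]$, let $I_j=[a_j,b_j]$ be the convex hull of the levels of the marked points on the top of $B_j$. Let $I_j'=[a_j',b_j']$ be the same for the bottom. We say that a family of cylinders \emph{tiles} an interval if their level intervals subdivide it. The empty family tiles a point.

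\begin{lem}\label{L:cross}
The wall bounds exactly two strips $X^+$ and $X^-$. They are obtained by adding $it\rho$ to the periods, for small $t>0$ and $t<0$ respectively. The classes of $X^\pm$ are $\B$ and a class $\A^\pm$ of new cylinders. Moreover:
\begin{enumerate}
\item The level interval of $B_j$ is $[a_j,b_j']$ on $X^+$ and $[a_j',b_j]$ on $X^-$. For each sign, the weights $w_j^\pm$ of the $B_j$ on $X^\pm$ are proportional to the $h_j$.
\item Let $s$ be an edge of $Y[\xi]$ on the top of $B_j$ and the bottom of $B_k$, and let $x$ be the level of its left endpoint. On $X^\pm[\xi]$ the vertical segments through $s$, from $B_j$ to $B_k$, all cross the same cylinders of $\A^\pm$. These cylinders form a lower part $L^\pm(s)$ and an upper part $U^\pm(s)$, where
\begin{align*}
L^+(s)&\text{ tiles }[a_j,x],& U^+(s)&\text{ tiles }[x,b_k'],\\
L^-(s)&\text{ tiles }[x,b_j],& U^-(s)&\text{ tiles }[a_k',x].
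\end{align*}
\item The circumference of $A\in\A^\pm$ is the sum of $\xi(s)$ over the edges $s$ with $A\in L^\pm(s)\cup U^\pm(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Adding $it\rho$ to $Y[\xi]$ moves each marked point $z$ vertically by $t\,r(z)$. For small $t$ the core curves of the $B_j$ persist. On their complement the imaginary part of the differential is exact, with a primitive equal to $t\,r(z)$ at each marked point $z$. The horizontal leaves there lie in level sets of this primitive. So $Y[\xi]+it\rho$ is horizontally periodic, $\rho$ vanishes on its edges, and each new cylinder $C$ has height $t\Delta(C)$.

We next lift this deformation to $\cM$. Triangulate the cylinders of $Y$ by cross curves, so that each triangle has one edge as its base. Give the sides the periods
\[\xi+\e\Re\omega+i(\Im\omega+t\rho).\]
A triangle with base outside $Z$ is nondegenerate for all small $\e\geq 0$ and $t$. A triangle with base in $Z$ keeps a horizontal base and a positive height, so it is nondegenerate for $\e>0$. We thus obtain a surface $X\in\cM$.

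Setting $\e=0$ collapses the triangles of the second kind along horizontal segments, and yields $Y[\xi]+it\rho$. This map takes horizontal leaves to horizontal leaves, and the only edges it collapses are those of $Z$. Hence $X$ is horizontally periodic, $X[\xi]=Y[\xi]+it\rho$, and $(X,\xi,\rho)$ is a strip.

By Lemma \ref{L:strip}, one of the two classes satisfies $t\Delta<0$. It contains no new cylinder, and the $B_j$ are all $\cM$--parallel, so this class is $\B$. For small $t$ the surface $X[\xi]$ has no short saddle connections, so the thin new class can be flattened, which returns the wall. Conversely, if the wall collapses a class $\A$ of some strip, then $\rho\in\Span(\sigma_\A,\sigma_\B)$. That strip is therefore $X^+$ or $X^-$ up to stretching.

The top of $B_j$ passes through the lowest of the marked points formerly on its top. Its bottom passes through the highest of those formerly on its bottom. This gives the level intervals in (1). The new height of $B_j$ is $h_j-|t|w_j^\pm$. By Lemma \ref{L:strip} it is proportional to $w_j^\pm$, and hence so is $h_j$.

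The deformation does not change the vertical foliation. So the segments in (2) sweep out a rectangle of width $\xi(s)$, possibly of height zero, with no marked point in its interior. These rectangles partition $\A^\pm$, which gives (3). The left endpoint of $s$ lies on the left side of the rectangle, and the horizontal separatrix from it divides the rectangle into a lower and an upper part. Since levels change monotonically up the rectangle, (2) follows.
\end{proof}

Fix one of the two strips $X$. Write $\A=\{A_i\}$ for its new class and $w_j$ for the weights of the $B_j$ on it. In (2) we may choose $s$ so that $x$ is either endpoint of $I_j$, or either endpoint of $I_k'$. Therefore:
\begin{equation}\label{E:tile}
\text{each of $I_j$ and $I_j'$ is tiled by distinct cylinders of $\A$.}
\end{equation}
On the other hand, $|I_j|+|I_j'|=w_j^++w_j^-$ by (1), and this is proportional to $w_j$. So there are a number $\lambda=\lambda(Y,X)>0$ and integers $N_{ji}\in\{0,1,2\}$ such that
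\begin{equation}\label{E:attack}
\lambda\, w_j=|I_j|+|I_j'|=\sum_i N_{ji}\,w(A_i)\qquad\text{for all }j.
\end{equation}

\begin{lem}\label{L:perron}
Suppose that walls $Y$ and $Y'$ collapse the two different classes of a strip $X$. Then $\Lambda=\lambda(Y,X)\lambda(Y',X)$ is a weak Perron number, and $\Lambda\le H$.
\end{lem}

\begin{proof}
Let $N$ and $N'$ be the matrices in \eqref{E:attack} for the two walls. The weights of $\B$ form a positive eigenvector of the nonnegative integer matrix $NN'$, with eigenvalue $\Lambda$. So $\Lambda$ is the spectral radius of $NN'$, and is a weak Perron number. The row sums of $NN'$ are at most $4|\A||\B|\le(|\A|+|\B|)^2\le H$.
\end{proof}

\section{The Rigidity Theorem}\label{S:rigid}

Fix a wall $(Y,\xi,\rho)$. Let $\cG$ be the collection of all walls and strips that can be reached from it by repeatedly passing from a wall to a strip it bounds, or from a strip to a wall bounding it. These moves preserve the components of the degenerate surface, its marked points, and their levels.

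Fix a component $S$, and let $R\subset\bR$ be its finite set of levels. \emph{In this section we consider only cylinders and edges in $S$.}

Let $f:R\to\bR$ be a function. For $I=[x,y]$ with $x,y\in R$, write $f(I)=f(y)-f(x)$. The \emph{slope} of a cylinder $C$ of a strip is $m(C)=f(I)/|I|$, where $I$ is the level interval of $C$. For a cylinder $B_j$ of a wall, define
\begin{equation}\label{E:mbar}
\overline m_j=\frac{f(I_j)+f(I_j')}{|I_j|+|I_j'|}=\frac{w_j^+m_j^++w_j^-m_j^-}{w_j^++w_j^-},
\end{equation}
where $m_j^\pm$ is the slope of $B_j$ on $X^\pm$. The second equality follows from Lemma \ref{L:cross}(1).

\begin{thm}[The Rigidity Theorem]\label{T:rigid}
Suppose that to each wall $Y\in\cG$ and each strip $X$ that it bounds one can assign an affine map $\varphi_{Y,X}:\bR\to\bR$, in such a way that
\begin{enumerate}
\item $\overline m_j=\varphi_{Y,X}(m(B_j))$ for all $j$, where the slopes are taken on $X$, and
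\item if $Y$ and $Y'$ collapse different classes of $X$, then the derivatives of $\varphi_{Y,X}$ and $\varphi_{Y',X}$ have product $1$.
\end{enumerate}
Then $f$ is the restriction of an affine function.
\end{thm}

\begin{proof}
\emph{Step 1: it suffices to find one strip on which the slope is constant on each class.}

Every cylinder has another directly above it. So there is a closed chain of cylinders, each directly above the last. Along this chain, $\sum\Delta(C)=0$ and $\sum m(C)\Delta(C)=0$. Since $\Delta$ has opposite signs on the two classes, both classes occur in the chain and the two constant slopes have a common value $m$. Then $f(x)-mx$ takes the same value at the two ends of every level interval. It is constant on $R$, because $S$ is connected.

\smallskip
\emph{Step 2: the ranges of slopes agree.}

For a class $\A$ of a strip $X$, let $J(\A)$ be the convex hull of its slopes. Let $\B$ be the other class, and let $Y$ and $Y'$ collapse $\A$ and $\B$ respectively. By \eqref{E:tile}, each $\overline m_j$ on $Y$ is a weighted mean of slopes of $\A$. Thus
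\[\varphi_{Y,X}(J(\B))\subset J(\A),\qquad\text{and likewise}\qquad\varphi_{Y',X}(J(\A))\subset J(\B).\]
Comparing lengths and using hypothesis (2), we find that both inclusions are equalities.

If some $J(\A)$ is a point, we are done by Step 1. Assume from now on that none is.

Hypothesis (2) shows that the derivative of $\varphi_{Y,X}$ is the same for all $Y$ collapsing $\A$. Since all these maps send $J(\B)$ onto $J(\A)$, they equal a single map $\varphi$. For the same reason $\varphi_{Y',X}=\varphi^{-1}$ for all $Y'$ collapsing $\B$. Also, at every wall,
\begin{equation}\label{E:ranges}
J(\A^+)=J(\A^-)=\text{the convex hull of the }\overline m_j .
\end{equation}

\smallskip
\emph{Step 3: a convexity inequality.}

For a class $\A$ of a strip, let $u$ be an affine map taking $J(\A)$ onto $[-1,1]$. It is unique up to sign, so we may define
\[V(\A)=\frac{\sum_{A\in\A}c(A)\,w(A)\,u(m(A))^2}{\sum_{A\in\A}c(A)\,w(A)} .\]

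Consider a wall. By \eqref{E:ranges}, the same $u$ serves for $\A^+$ and $\A^-$. Fix $j$, and let $\Pi_j$ be the set of pairs $(s,A)$ such that either
\begin{itemize}
\item $s$ is on the top of $B_j$ and $A\in L^+(s)\sqcup L^-(s)$, or
\item $s$ is on the bottom of $B_j$ and $A\in U^+(s)\sqcup U^-(s)$.
\end{itemize}
Give the pair $(s,A)$ the mass $\xi(s)w(A)$.

By Lemma \ref{L:cross}(2), the cylinders paired with a given top edge tile $I_j$, and those paired with a given bottom edge tile $I_j'$. So $\Pi_j$ has total mass $c(B_j)(|I_j|+|I_j'|)$, and the mean of $m(A)$ over $\Pi_j$ is $\overline m_j$. Jensen's inequality gives
\begin{equation}\label{E:jensen}
c(B_j)\,(|I_j|+|I_j'|)\,u(\overline m_j)^2\le\sum_{(s,A)\in\Pi_j}\xi(s)\,w(A)\,u(m(A))^2 .
\end{equation}
Equality holds only if $m(A)=\overline m_j$ for every $(s,A)\in\Pi_j$.

Sum \eqref{E:jensen} over $j$ and divide by the total mass. By \eqref{E:attack}, \eqref{E:ranges} and hypothesis (1), the left side becomes $V(\B)$, computed on either strip. By Lemma \ref{L:cross}(3), each $A\in\A^+\sqcup\A^-$ receives total mass $c(A)w(A)$ on the right side. Hence
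\begin{equation}\label{E:sub}
V(\B)\le\theta\,V(\A^+)+(1-\theta)\,V(\A^-)\qquad\text{for some }0<\theta<1 .
\end{equation}

\smallskip
\emph{Step 4: the maximum principle.}

Slopes and weights take finitely many values on $\cG$, because $R$ is finite. Ratios of circumferences within a class take finitely many values by (F4). So $V$ takes finitely many values on $\cG$.

Choose a strip $X$, with classes $\A$ and $\B$, for which $V(\B)$ is maximal. Then \eqref{E:sub} is an equality at every wall collapsing $\A$, and $V(\A)$ is maximal too. Therefore \eqref{E:sub} is also an equality at every wall collapsing $\B$. It follows that \eqref{E:jensen} is an equality for all $j$, at every wall bounding $X$.

Label each $A\in\A$ by $m(A)$ and each $B\in\B$ by $\varphi(m(B))$. We claim that two cylinders sharing an edge have the same label.

Let $C$ be the lower cylinder and $C'$ the upper one. By Step 2 the two classes play symmetric roles, so we may assume $C'\in\A$. Twist $\A$ so that the downward separatrix from a marked point $z$ on the top of $C'$ crosses $C'$ and meets the interior of the shared edge. This is an open condition on the twist, so we may also assume that Lemma \ref{L:collapse} applies.

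Follow the separatrix until it first reaches a cylinder $B_j\in\B$. On the resulting wall, $z$ lies at that point of the top of $B_j$. Let $s$ be the edge of this top that starts there. The cylinders crossed by the separatrix are exactly the lower part associated to $s$. By the equality in \eqref{E:jensen}, all of them have slope $\overline m_j=\varphi(m(B_j))$. The cylinder $C'$ is one of them, and $C$ is either one of them or $B_j$. This proves the claim.

Since $S$ is connected, all labels agree. So the slope is constant on each class of $X$, and Step 1 finishes the proof.
\end{proof}

\section{Generators for the field of definition}\label{S:field}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $F\subset\bk$ be generated by the weak Perron numbers in $\bk$ that are at most $H$. Since $\bk$ is totally real, it suffices to show that every embedding $\tau:\bk\to\bR$ fixing $F$ is the identity.

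Let $Y$ be reduced, and consider two cylinders of $Y$ that share an edge. Take the wall given by Corollary \ref{C:keep}, and let $S$ be the component containing both cylinders. All levels lie in $\bk$, so all weights and all the numbers $\lambda$ lie in $\bk$.

We apply the Rigidity Theorem to $f=\tau|_R$. By \eqref{E:attack}, at any wall and either strip it bounds,
\[\overline m_j=\frac{\tau(\lambda w_j)}{\lambda w_j}=\frac{\tau(\lambda)}{\lambda}\,m(B_j).\]
So hypothesis (1) holds, with the map given by multiplication by $\tau(\lambda)/\lambda$. The product in hypothesis (2) is $\tau(\Lambda)/\Lambda$, with $\Lambda$ as in Lemma \ref{L:perron}. This equals $1$ because $\Lambda\in F$.

Hence $\tau$ is affine on $R$, and so it fixes every ratio of two weights in $S$. By Lemma \ref{L:cross}(1), it fixes the ratio of the heights of our two cylinders. Since $Y$ is connected, $\tau$ fixes all ratios of heights on $Y$. These ratios generate $\bk$, by (F1) applied to $\Im\omega/h_1$. So $\tau$ is the identity, and $F=\bk$.

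It remains to bound the discriminant. Choose weak Perron numbers $\Lambda_1,\dots,\Lambda_l\le H$ generating $\bk$, such that $\Lambda_i$ has degree $d_i\ge2$ over $\bQ(\Lambda_1,\dots,\Lambda_{i-1})$. The monomials $\prod\Lambda_i^{k_i}$ with $0\le k_i<d_i$ are algebraic integers and form a $\bQ$--basis of $\bk$. The sum of their total degrees is
\[\frac d2\sum_i(d_i-1)\le\frac{d(d-1)}2 .\]
Every conjugate of a monomial of total degree $k$ has absolute value at most $H^k$. By Hadamard's inequality, the discriminant of this basis is at most $d^{\,d}H^{d(d-1)}$. It is a nonzero integer multiple of $\disc\bk$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:hol}]
If $(X,\omega)\in\cM$, then $\bk(\cM)$ lies in the holonomy field of $(X,\omega)$ by \cite[Theorem 1.1]{W1}. So (1) follows from Theorem \ref{T:main}.

For (2) we argue as in \cite[Section 8]{W1}. In the minimal stratum $p$ is injective. So any $\cM$ properly containing the orbit has rank at least two, and is defined over $\bQ$ by (1). Its tangent space then contains the $g$ Galois conjugates of $\Span(\Re\omega,\Im\omega)$. These span $H^1$ by \cite[Theorem 1.5]{W1}.
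\end{proof}

\section{Counting affine invariant submanifolds}\label{S:count}

We say that an object \emph{has $K$ possibilities} if it lies in a set of size at most $K$ that does not depend on $\cM$. All implied constants below are absolute and computable. A diagram is given by two permutations of at most $4g-4$ edges, so it has $g^{O(g)}$ possibilities.

We count levels first, then heights, then lengths of edges, and finally tangent spaces.

\begin{lem}\label{L:levels}
Let $R$ be the set of levels of a component of a wall, translated and scaled so that $\min R=0$ and $\max R=1$. Given $k=|R|$, the set $R$ has $(2k^8)^k$ possibilities.
\end{lem}

\begin{proof}
By Lemma \ref{L:cross}(1), for each wall in $\cG$ and any two of its cylinders in the component,
\begin{equation}\label{E:quad}
w_j^+w_l^-=w_l^+w_j^- .
\end{equation}
Each weight is a difference of two levels. Regard \eqref{E:quad} as a system of equations of degree at most two in the $k-2$ levels other than $0$ and $1$. There are at most $k^8$ equations of this shape.

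A vector in the kernel of the Jacobian at $R$ is a function $f:R\to\bR$, with $f(0)=f(1)=0$, whose slopes satisfy
\[m_j^++m_l^-=m_l^++m_j^- .\]
Thus at each wall $m_j^+-m_j^-$ is independent of $j$. So is $w_j^+/w_j^-$. By \eqref{E:mbar}, each difference $\overline m_j-m_j^\pm$ is then independent of $j$. The Rigidity Theorem applies, with every $\varphi_{Y,X}$ a translation. So $f$ is affine, and hence zero.

Therefore $R$ is a nondegenerate solution of some $k-2$ of the equations. By B\'ezout's theorem, each such subsystem has at most $2^{k-2}$ isolated solutions.
\end{proof}

\begin{lem}\label{L:heights}
Let $Y$ be reduced, with a given diagram.
\begin{enumerate}
\item The vector of heights of $Y$, up to scale, has $g^{O(g^2)}$ possibilities.
\item Given this vector, the data of $Z$ and the level function of a wall $(Y,\xi,\rho)$ have $g^{O(g)}$ possibilities. Here levels are taken up to one common scale factor and an additive constant on each component.
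\end{enumerate}
\end{lem}

\begin{proof}
For a wall, record the set $Z$, the normalized set of levels of each component, and the assignment of levels to marked points. There are at most $e$ marked points in all, since each is the left endpoint of an edge. By Lemma \ref{L:levels}, the record has $g^{O(g)}$ possibilities.

By Lemma \ref{L:cross}(1), the record determines the ratios of heights within each component. By Corollary \ref{C:keep}, the records of at most $e$ walls determine all ratios of heights. This proves (1). Once the heights are known, the proportionality of $w_j^+$ and $h_j$ determines the relative scales of the components. This proves (2).
\end{proof}

\begin{lem}\label{L:short}
Let $X$ be a strip, twisted so that Lemma \ref{L:collapse} applies to both classes. Let $Y$ and $Y'$ be the walls collapsing $\A$ and $\B$. Then the following hold in $H_1(X,\Sigma)$, as do the statements with the two classes exchanged.
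\begin{enumerate}
\item Each edge of $Y$ is an edge of $X$, or a signed sum of at most $e$ cross curves of cylinders of $\A$.
\item Each edge of $X$, and some cross curve of each cylinder of $\B$, is a signed sum of at most $2e+1$ edges of $Y'$.
\end{enumerate}
\end{lem}

\begin{proof}
Work on $X_\e$, as in the proof of Lemma \ref{L:collapse}.

An edge of $Y$ that is not an edge of $X$ is represented by the segment joining the two singular points on the sides of a rectangle. This segment crosses each cylinder of $\A$ at most once. Sliding each point where it crosses an edge to an endpoint of that edge gives (1).

At most $2e$ vertical separatrices cut $\B$ into rectangles, and each meets a given cylinder or edge at most once. So an edge of $X$ flattens to a path of at most $2e+1$ edges of $Y'$. The same holds for a cross curve whose horizontal displacement is less than the circumference. This gives (2).
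\end{proof}

\begin{lem}\label{L:lengths}
Let $Y$ be reduced, with a given diagram. Then the image $W(Y)$ of $T$ in $\bR^{E(Y)}$ has $g^{O(g^3)}$ possibilities.
\end{lem}

\begin{proof}
Fix the heights of $Y$, using Lemma \ref{L:heights}(1), and let $\B$ be its set of cylinders.

We first show that every vertex of $P(Y)$ lies on a two dimensional face on whose direction space the intersection form is nonzero. Suppose the form is nonzero on a face of dimension at least three containing the vertex. The facets of this face through the vertex have at least three independent defining functionals. A nonzero alternating form that vanishes on $\ker v$ has the shape $v\wedge v'$, and this cannot hold for three independent $v$. So the form is nonzero on one of these facets. Starting from $P(Y)$ and descending, we reach the required face $Q$.

The space $W(Y)$ is spanned by at most $e$ vertices. Let $T_Q\subset T$ be spanned by $\Im\omega=\sigma_\B$ and the points of $Q$. It now suffices to show that the image of $T_Q$ in $\bR^{E(Y)}$ has $g^{O(g^2)}$ possibilities.

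The space $T_Q$ is four dimensional and symplectic. It is the annihilator in $T$ of the set $Z_Q$ of edges that vanish on $Q$. Every side of the polygon $Q$ is good. Two adjacent sides give walls $(Y,\xi_1,\rho_1)$ and $(Y,\xi_2,\rho_2)$, and
\[T_Q\cap\sigma_\B^\perp=\Span(\sigma_\B,\rho_1,\rho_2).\]

To find a fourth vector, pass from the first wall to a strip $X$ with classes $\A$ and $\B$. Twist and collapse $\B$ to obtain a wall $(Y',\xi',\rho_1)$. The surface $Y'$ is reduced. The set $Z\supset Z_Q$ of the first wall is also the set of edges of $Y'$ on which $\xi'$ vanishes.

Let $\zeta$ be in the relative interior of $Q$. For small $\delta>0$, the class $\xi'+\delta\zeta$ is admissible on $Y'$ and vanishes on exactly the edges in $Z_Q$. So $T_Q=T_{Q'}$ for a two dimensional face $Q'$ of $P(Y')$. The sides of $Q'$ are good, since $T_Q$ is symplectic. Together with $\sigma_\A$, the classes that Lemma \ref{L:good} attaches to these sides span $T_Q\cap\sigma_\A^\perp$. This hyperplane differs from $T_Q\cap\sigma_\B^\perp$, and both contain $\sigma_\A$. So one of these classes, say $\rho'$, satisfies
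\[T_Q=\Span(\sigma_\B,\rho_1,\rho_2,\rho').\]

We now count. The class $\sigma_\B$ vanishes on $E(Y)$. By Lemma \ref{L:heights}(2), $\rho_1$ and $\rho_2$ have $g^{O(g)}$ possibilities up to scale. The diagram of $Y'$ has $g^{O(g)}$ possibilities. Given $\rho_1$, so do the heights of $Y'$ up to scale, because they are proportional to differences of levels of $\rho_1$. By Lemma \ref{L:heights}(2) again, the levels of $\rho'$ then have $g^{O(g)}$ possibilities.

The value of $\rho'$ on an edge of $Y'$, or on a cross curve of a cylinder of $\A$, is a difference of two levels in one component. By Lemma \ref{L:short}, its value on each edge of $Y$ is a sum of at most $2e+1$ such differences. Hence the restriction of $\rho'$ to $E(Y)$ has $g^{O(g^2)}$ possibilities up to scale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:count}]
By Lemmas \ref{L:reduced}, \ref{L:good} and \ref{L:cross}, there is a strip $X$. Choose $Y$, $Y'$ and one cross curve in each cylinder as in Lemma \ref{L:short}. Use the edges of $X$ and these cross curves as coordinates on $H^1(X,\Sigma;\bR)$.

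Let $W_\A$ be the projection of $T$ to the coordinates given by the edges and the cross curves of $\A$. Define $W_\B$ in the same way. By Lemma \ref{L:short}(2), these spaces are the images of $W(Y)$ and $W(Y')$ under integer matrices with $g^{O(g^2)}$ possibilities. By Lemma \ref{L:lengths}, the pair $(W_\A,W_\B)$ has $g^{O(g^3)}$ possibilities.

We claim that $T$ is the set of all classes $\eta$ whose two projections lie in $W_\A$ and $W_\B$. Given such an $\eta$, subtract an element of $T$ so that its first projection is zero. Its second projection agrees with that of some $\zeta\in T$. Then $\zeta$ vanishes on all edges, so $\zeta=x\sigma_\A+y\sigma_\B$ for some $x,y$. It follows that $\eta=y\sigma_\B\in T$, which proves the claim.

Thus the diagram of $X$, its cross curves, and the subspace $T$ together have $g^{O(g^3)}$ possibilities. These data determine a nonempty open subset of $\cM$. It consists of the surfaces built from the diagram with periods in $T\otimes\bC$, near those for which all edges are real and positive and all heights are positive. Such an open subset determines $\cM$.
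\end{proof}

\begin{thebibliography}{EMMW}

\bibitem[A1]{A1} P. Apisa, \emph{$GL_2\bR$ orbit closures in hyperelliptic components of strata}, Duke Math. J. \textbf{167} (2018).

\bibitem[A2]{A2} P. Apisa, \emph{Invariant subvarieties of minimal homological dimension, zero Lyapunov exponents, and monodromy}, arXiv:2103.02133.

\bibitem[AA]{AA} P. Apisa and D. Aulicino, \emph{Algebraically primitive invariant subvarieties with quadratic field of definition}, arXiv:2404.10273.

\bibitem[AW]{AW} P. Apisa and A. Wright, \emph{High rank invariant subvarieties}, Ann. of Math. \textbf{198} (2023).

\bibitem[AEM]{AEM} A. Avila, A. Eskin and M. M\"oller, \emph{Symplectic and isometric $SL(2,\bR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. \textbf{732} (2017).

\bibitem[BU]{BU} G. Baldi and D. Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.

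\bibitem[Ca]{Ca} K. Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[CW]{CW} D. Chen and A. Wright, \emph{The WYSIWYG compactification}, J. Lond. Math. Soc. \textbf{103} (2021).

\bibitem[EFW]{EFW} A. Eskin, S. Filip and A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. \textbf{188} (2018).

\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\bR)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\bR)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

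\bibitem[Fi1]{F1} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. \textbf{205} (2016).

\bibitem[Fi2]{F2} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. \textbf{183} (2016).

\bibitem[Fi3]{F3} S. Filip, \emph{Translation surfaces: dynamics and Hodge theory}, EMS Surv. Math. Sci. \textbf{11} (2024).

\bibitem[HW]{HW} W. P. Hooper and B. Weiss, \emph{Rel leaves of the Arnoux--Yoccoz surfaces}, Selecta Math. \textbf{24} (2018).

\bibitem[Mc]{Mc} C. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[MW]{MW} M. Mirzakhani and A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. \textbf{209} (2017).

\bibitem[SW]{SW} J. Smillie and B. Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. \textbf{142} (2004).

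\bibitem[W1]{W1} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

\bibitem[W2]{W2} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. \textbf{19} (2015).

\bibitem[W3]{W3} A. Wright, \emph{A tour through Mirzakhani's work on moduli spaces of Riemann surfaces}, arXiv:1905.01753.

\end{thebibliography}

\end{document}
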